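\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\s1{{S^1}}
\def\psl{{{\rm PSL}(2,\RR)}}
\def\uone{{\rm U(1)}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\I{{\mathcal I}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\S{{\mathcal S}}
\def\X{{\mathcal X}}
\def\Vir{{\rm Vir}}
\def\Ad{{\rm Ad}\,}
\def\Exp{{\rm Exp}}
\def\Dom{{\rm Dom}\,}
\def\Diff{{\rm Diff}^+(\s1)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{\bf The Dual of a Conformal Net and the Failure of Strong Additivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

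\begin{document}
\maketitle

\begin{abstract}
We prove that the dual net of a diffeomorphism covariant net on the circle is
diffeomorphism covariant and that, unless the net is strongly additive, it has
the $\uone$ current net as a tensor factor. The dual of the Virasoro net with
any central charge $c>1$ is the $\uone$ current net itself. Every
diffeomorphism covariant net which is not strongly additive has a continuum of
sectors with infinite statistical dimension.
\end{abstract}

\section{Introduction}

Strong additivity asks that the algebra of an interval be generated by the
algebras of the two intervals left when a point is removed. It is equivalent to
Haag duality on the real line, it is part of the definition of complete
rationality \cite{KLM}, and it is a standing hypothesis in much of the theory of
nets on $\s1$. It holds for the Virasoro nets with $c\leq 1$ \cite{KL,Xu}, and
Longo and Xu proved it for split diffeomorphism covariant nets with finite
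$\mu$-index \cite{LX}. On the other hand Buchholz and Schulz-Mirbach showed that
it fails for the Virasoro nets with $c>1$ \cite{BS}.

There is a canonical remedy. By a theorem of Guido, Longo and Wiesbrock
\cite{GLW}, every net $\A$ has a strongly additive {\it dual net} $\A^d$ with
the same algebras for half-lines. The M\"obius symmetry of $\A^d$ is a new one.
It is obtained from modular theory, and the construction does not say whether
$\A^d$ has an energy-momentum tensor. The dual nets computed in \cite{GLW} are
those of the derivatives of the $\uone$ current, which are only M\"obius
covariant. For a diffeomorphism covariant net $\A$ it has remained open, as far
as we know, whether $\A^d$ is diffeomorphism covariant, and what $\A^d$ is when
it differs from $\A$. This is so even for the Virasoro nets, cf.\ \cite{Tan},
where their dual nets in ground state representations are considered as a
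possible source of new M\"obius covariant nets.

Here we answer these questions. We prove (Theorem \ref{structure}) that $\A^d$
is always diffeomorphism covariant and that there are only two possibilities.
Either $\A=\A^d$, or
$$\A^d=\A_\uone\otimes\C$$
for a possibly trivial net $\C$, and on the real line the energy-momentum tensor
of $\A$ differs from that of $\A^d$ by the derivative of the $\uone$ current.
Thus the mechanism found in \cite{BS} is the only way in which strong additivity
can fail. We deduce that the dual net of $\Vir_c$ is $\A_\uone$ for every $c>1$
(Theorem \ref{virasoro}), and that every other net with $c\leq 3/2$ is strongly
additive (Corollary \ref{smallc}). Finally we show (Theorem \ref{infinite})
that a net which is not strongly additive has a continuum of sectors with
infinite statistical dimension.

Our starting point is the method of Carpi \cite{C1}, who regards $\Vir_1$ as a
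subsystem of $\A_\uone$, restricts the automorphisms of \cite{BMT}, and reads
off infinite dimension from a chain of inclusions of factors (the underlying
index formula is Rehren's \cite{Reh}). In \cite{C2} the method was extended to
lowest weights $h\geq (c-1)/24$ of $\Vir_c$, for $c$ in a subset of
$(1,\infty)$ containing $[2,\infty)$. It needs an ambient net with a current,
and an abstract net does not come with one. We show that the dual net provides
it. The current is found by decomposing the energy-momentum tensor of $\A$ with
respect to the M\"obius symmetry of $\A^d$. This step is modelled on the
one-particle analysis in \cite{GLW}, see also \cite{FJ}, and it is made rigorous
by the energy inequality of Fewster and Hollands \cite{FH}. We also use the
argument of L\"uscher and Mack \cite{Mack} and, as in \cite{CW,W}, the
approximation of vector fields in a norm of order $3/2$.

\section{Conformal nets, their representations and dual nets}

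We write $\I$ for the set of open intervals of $\s1$ which are neither empty nor
dense, and $I^c$ for the interior of the complement of $I\in\I$. A {\it M\"obius
covariant net} is an isotonous and local family $\A=\{\A(I)\}_{I\in\I}$ of von
Neumann algebras on a separable Hilbert space $\H$. It is covariant under a
positive energy representation $U$ of $\psl$, and the invariant vectors are the
multiples of a cyclic unit vector $\Omega$. We use the following consequences
\cite{GF,GL,FJ}.
\begin{itemize}
\item[(i)] Each $\A(I)$ is a factor, $\Omega$ is cyclic and separating for it,
and $\A(I)'=\A(I^c)$.
\item[(ii)] $\A(I)$ is generated by the $\A(I_1)$ with
$\overline{I_1}\subset I$, and it is the intersection of the $\A(I_1)$ with
$\overline I\subset I_1$.
\item[(iii)] The modular group of $(\A(I),\Omega)$ is given by the M\"obius
transformations preserving $I$. The modular conjugation extends $U$ to the
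reflection exchanging $I$ and $I^c$.
\end{itemize}
The net is {\it strongly additive} if $\A(I_1)\vee\A(I_2)=\A(I)$ whenever
$I_1,I_2$ arise from $I$ by removing a point. We call it a {\it conformal net}
if $U$ extends to a strongly continuous projective representation of $\Diff$
such that $\Ad U(\gamma)$ maps $\A(I)$ onto $\A(\gamma I)$, and is the identity
on $\A(I)$ when $\gamma$ is the identity on $I$. The trivial net, with
$\H=\CC$, is admitted only as a tensor factor.

We identify $\s1$ with $\RR\cup\{\infty\}$ by $x=\tan(\theta/2)$, and call
$I\in\I$ {\it bounded} if $\overline I\subset\RR$. Test functions are real
unless otherwise stated. A smooth vector field $f(x)\partial_x$ on $\s1$ is
denoted by $f$, and $f'$ means $df/dx$. The M\"obius vector fields are the
polynomials of degree at most two, and the rotations $R_t$ are generated by
$r(x)=(1+x^2)/2$. We denote by $h_n$ the Fourier coefficients of a function $h$
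on $\s1$ and, for a vector field $f$, by $f_n$ those of $\tilde f=f/r$.

A conformal net carries a representation $\{L_n\}$ of the Virasoro algebra with
central charge $c>0$, see \cite{GW,C2,CW}. The {\it energy-momentum tensor}
$T(f)=\sum_n f_nL_n$ is essentially self-adjoint on the finite energy vectors
and preserves $C^\infty(L_0)$. Its closure, denoted by the same symbol,
generates $U(\Exp\,tf)$ and is affiliated with $\A(I)$ if $f$ is supported in
$I$. The {\it Virasoro net} $\Vir_c$ is the net generated by $T$ on the cyclic
subspace of $\Omega$.

A {\it representation} of $\A$ is a family $\pi$ of normal representations
$\pi_I$ of the $\A(I)$ on a separable Hilbert space, compatible with inclusions.
A {\it sector} is the equivalence class of an irreducible representation. For a
conformal net every representation is M\"obius covariant \cite{DFK}, and its
{\it statistical dimension} is
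\begin{equation}
d(\pi)=[\pi_{I^c}(\A(I^c))':\pi_I(\A(I))]^{1/2},\qquad I\in\I.
\end{equation}
If $d(\pi)$ is finite, this inclusion has a normal conditional expectation.
Write $r=f^{(1)}+f^{(2)}$ with each summand supported in an interval. The {\it
conformal Hamiltonian} of $\pi$ is the closure of
$\pi(T(f^{(1)}))+\pi(T(f^{(2)}))$, cf.\ \cite{W}. The bottom of its spectrum is
the {\it lowest weight}, which depends only on the class of $\pi$.

For a bounded interval $I=(a,b)$ put
\begin{equation}
\A^d(I)=\bigl(\A(-\infty,a)\vee\A(b,\infty)\bigr)'\supset\A(I).
\end{equation}
By \cite[Section 1]{GLW} these algebras extend to a strongly additive M\"obius
covariant net $\A^d$ on $\H$, the {\it dual net}, with vacuum $\Omega$. Its
representation $V$ of $\psl$ agrees with $U$ on translations and dilations of
$\RR$, and $\A^d(I)=\A(I)$ if $I$ is a half-line. The net $\A$ is strongly
additive if and only if $\A^d=\A$, and then $V=U$.

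The {\it $\uone$ current net} $\A_\uone$ acts on the Fock space $\F$ of
operators $J_n$ with $[J_m,J_n]=m\delta_{m+n,0}$, $J_n^*=J_{-n}$ and $J_0=0$.
It is generated by the unitaries $W(h)=e^{iJ(h)}$, where $J(h)=\sum_nh_nJ_n$.
It is a strongly additive conformal net with $c=1$, whose energy-momentum tensor
$\Theta_\F$ is given by the Sugawara construction \cite{BMT,BS}. On the smooth
vectors, which are preserved by $W(u)$, one has
\begin{eqnarray}
\Ad W(u)\,J(h)&=&J(h)+\frac1{2\pi}\int u'h\,dx,\label{weylJ}\\
\Ad W(u)\,\Theta_\F(f)&=&\Theta_\F(f)+J(fu')+\frac1{4\pi}\int f u'^2\,dx.
\label{weylT}
\end{eqnarray}
Moreover
\begin{equation}\label{covJ}
\Ad e^{i\Theta_\F(f)}\,W(h)=W(h\circ\Exp(-f)).
\end{equation}

Finally we recall a realization of the irreducible representation $\K_n$ of
$\psl$ with lowest weight $n\geq1$, cf.\ \cite[Section 2]{GLW}. Let $\E_n$ be
the space of $g\in C^\infty(\RR)$ such that $x^{2n-2}g(-1/x)$ is smooth at $0$,
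with the action $(\gamma_*g)(\gamma x)=\gamma'(x)^{n-1}g(x)$. Thus $\E_1$
consists of the functions and $\E_2$ of the vector fields on $\s1$. One can take
$\K_n=L^2(\RR_+,dp)$. There is an equivariant real linear map
$\varphi_n:\E_n\to\K_n$ which vanishes on the polynomials of degree at most
$2n-2$ and satisfies
\begin{equation}
\varphi_n(g)(p)=p^{n-1/2}\,\hat g(p),\qquad
\hat g(p)=\int g(x)e^{ipx}dx,\qquad g\in C_c^\infty(\RR).
\end{equation}
The translation-dilation group acts on $L^2(\RR_+)$ irreducibly and in the same
way for all $n$. With this normalization
\begin{equation}\label{norms}
\|J(h)\Omega\|^2=\frac{\|\varphi_1(h)\|^2}{4\pi^2},\qquad
\|T(f)\Omega\|^2=\frac{c\,\|\varphi_2(f)\|^2}{48\pi^2}.
\end{equation}

\section{Decomposing the energy-momentum tensor}

Throughout this section $\A$ is a conformal net and $\B=\A^d$. We denote by $L$
the generator of rotations of $V$, and put $\D=C^\infty(L)$. The generator
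$P=T(1)$ of translations is common to $U$ and $V$. As in any positive energy
representation of $\psl$, the generators of $V$ are bounded relative to $1+L$,
and each $V(\gamma)$ is bounded on $\Dom L$ in the graph norm.

The usual energy bounds for $T$ involve $L_0$, which has no evident relation
with $L$. We therefore begin with bounds in terms of $P$. Fix
$\chi\in C_c^\infty(\RR)$ with $\chi\geq0$ and $\chi=1$ on $[-1,1]$, and put
$k_R(x)=\chi(x/R)^2$.

\begin{lemma}\label{Pbound}
Let $I$ be bounded. There is $C_I>0$ such that, for all $f\in C_c^\infty(I)$, we
have $\Dom P\subset\Dom T(f)$ and
$$\|T(f)\psi\|\leq C_I\|f\|_{C^2}\|(1+P)\psi\|,\qquad\psi\in\Dom P.$$
Every core for $P$ is a core for $T(f)$. Moreover
$\langle\psi,T(k_R)\psi\rangle\to\langle\psi,P\psi\rangle$ as $R\to\infty$, for
all $\psi\in\Dom P$.
\end{lemma}

\begin{proof}
Let $\psi\in C^\infty(L_0)$ be a unit vector. The sequence
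$\langle\psi,L_n\psi\rangle$ decreases rapidly, and $k_R\partial_x\to\partial_x$
uniformly on $\s1$. Hence the last assertion holds for such $\psi$. By
\cite[Theorem 4.1]{FH}, for nonnegative $G\in C_c^\infty(\RR)$,
$$\langle\psi,T(G)\psi\rangle\geq-\frac c{12\pi}\int\bigl((\sqrt G)'\bigr)^2dx.$$
Assume $\|f\|_{C^1}\leq1$ and take $G=2k_R\pm f$ with $I\subset[-R,R]$. The
integral is at most $|I|/4+O(1/R)$. Letting $R\to\infty$ and using homogeneity
in $f$ we get
\begin{equation}\label{formbound}
|\langle\psi,T(f)\psi\rangle|\leq C_I'\|f\|_{C^1}\langle\psi,(1+P)\psi\rangle.
\end{equation}
The same bound applies to $i[P,T(f)]=-T(f')$. The space $C^\infty(L_0)$ is
translation invariant, hence a core for all powers of $1+P$. Nelson's commutator
theorem \cite[Theorem X.36]{RS} now gives the operator bound, with a constant
controlled by the two form bounds, and the statement on cores.

Conjugating (\ref{formbound}) for $f=k_1$ by a dilation gives
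$\pm T(k_R)\leq C(R^{-1}+P)$ with $C$ independent of $R$. So the last assertion
extends to $\Dom P$.
\end{proof}

Decompose $V$ as
$$\H=\CC\Omega\oplus\bigoplus_{n\geq1}\K_n\otimes\M_n,$$
with multiplicity spaces $\M_n$. Let $\S(I)$ be the closure of the real space of
vectors $y\Omega$ with $y=y^*\in\B(I)$. By locality
${\rm Im}\langle\psi,\eta\rangle=0$ for $\psi\in\S(I)$ and $\eta\in\S(I^c)$.

\begin{lemma}\label{weights}
Let $m\geq1$ and let $v:L^2(\RR_+)\to\H$ be a bounded operator intertwining
translations and dilations. Assume that $v\varphi_m(f)\in\S(I)$ for every
bounded $I$ and $f\in C_c^\infty(I)$. Then there are $\tau_n\in\M_n$ such that
$$v\varphi_m(f)=\sum_{n=1}^m\varphi_n\bigl(\partial_x^{m-n}f\bigr)\otimes\tau_n,
\qquad f\in C_c^\infty(\RR).$$
\end{lemma}

\begin{proof}
Let $e_n$ be the projection onto $\K_n\otimes\M_n$. By Schur's lemma the range
of $v$ is orthogonal to $\Omega$, and $e_nv\psi=(-i)^{m-n}\psi\otimes\tau_n$ for
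some $\tau_n\in\M_n$. For $n\leq m$ this gives the terms in the statement. We
must show that $\tau_n=0$ for $n>m$.

For such $n$, $e_n$ is a spectral projection of the Casimir operator. By (iii)
it commutes with the modular operator and the modular conjugation of each
$\B(I)$, so it preserves $\S(I)$. If $I$ is bounded and $g\in C_c^\infty(I)$,
then
$$\varphi_n(g)\otimes\tau_n=e_nv\varphi_m(\partial_x^{n-m}g)\in\S(I).$$
By covariance $\varphi_n(g)\otimes\tau_n\in\S(I)$ for every $I\in\I$ and every
$g\in\E_n$ supported in $I$.

Now fix a bounded $I$ and $f\in C_c^\infty(I)$ with $\int f\neq0$. Put
$N=n+m-1\leq2n-2$. Choose $g\in\E_n$ vanishing near $\overline I$ and equal to
$x^N$ for large $|x|$. Then $g_0=g-x^N$ has compact support in $\RR$, and
$\varphi_n(g)=\varphi_n(g_0)$. Since $g$ is supported in $I^c$, Plancherel's
formula gives
\begin{align*}
0&={\rm Im}\,\langle e_nv\varphi_m(f),\varphi_n(g)\otimes\tau_n\rangle
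=\|\tau_n\|^2\,{\rm Im}\Bigl(i^{m-n}\int_0^\infty p^N\,
\overline{\hat f(p)}\,\hat g_0(p)\,dp\Bigr)\\
&=\pm\pi\|\tau_n\|^2\int f\,\partial_x^Ng_0\,dx
=\mp\pi N!\,\|\tau_n\|^2\int f\,dx.
\end{align*}
Hence $\tau_n=0$.
\end{proof}

By (\ref{norms}) the map $\varphi_2(f)\mapsto T(f)\Omega$ extends to a bounded
intertwiner of translations and dilations. It satisfies the assumption of the
lemma, because $\A(I)\subset\B(I)$ for bounded $I$. Therefore
\begin{equation}\label{vector}
T(f)\Omega=\varphi_2(f)\otimes\tau_2+\varphi_1(f')\otimes\tau_1,
\qquad f\in C_c^\infty(\RR).
\end{equation}
We define $\kappa=2\pi\|\tau_1\|$ and $c^d=48\pi^2\|\tau_2\|^2$. Taking norms in
(\ref{vector}) we find
\begin{equation}\label{charges}
c=c^d+12\kappa^2.
\end{equation}
The next lemma lifts (\ref{vector}) from vectors to operators.

\begin{lemma}\label{fields}
There are linear maps $\Phi$ on $\E_1$ and $\Theta$ on $\E_2$, with values in
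the symmetric operators on $\Dom L$, having the following properties.
\begin{itemize}
\item[{\rm(a)}] $\Phi(h)\Omega=\varphi_1(h)\otimes\tau_1$ and
$\Theta(f)\Omega=\varphi_2(f)\otimes\tau_2$. For $f\in C_c^\infty(\RR)$ we have
$T(f)=\Theta(f)+\Phi(f')$ on $\Dom L$.
\item[{\rm(b)}] $\Ad V(\gamma)\Phi(h)=\Phi(\gamma_*h)$ and
$\Ad V(\gamma)\Theta(f)=\Theta(\gamma_*f)$ for $\gamma\in\psl$.
\item[{\rm(c)}] $\|(\Theta(f)+\Phi(h))(1+L)^{-1}\|\leq
C\bigl(\|\tilde f\|_{C^3(\s1)}+\|h\|_{C^3(\s1)}\bigr)$.
\item[{\rm(d)}] $\Theta(f)+\Phi(h)$ preserves $\D$ and is essentially
self-adjoint on every core for $L$. Its closure is affiliated with $\B(I)$ if
$f$ and $h$ are supported in $I$.
\end{itemize}
\end{lemma}

\begin{proof}
For $I\in\I$ let $\X(I)$ be the real span of the restrictions to $\Dom L$ of the
operators $\Ad V(\gamma)T(f)$, where $f\in C_c^\infty(I_0)$, $I_0$ is bounded
and $\gamma I_0\subset I$. This makes sense by Lemma \ref{Pbound}. Each of these
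operators is self-adjoint and affiliated with $\B(I)$. Hence, for $X\in\X(I)$,
\begin{equation}\label{weak}
\langle X\psi,y\eta\rangle=\langle\psi,yX\eta\rangle,\qquad
y\in\B(I^c),\quad\psi,\eta\in\Dom L.
\end{equation}
Taking $\eta=\Omega$ shows that $X$ is determined by $X\Omega$.

Let $I$ be bounded, $s\in\RR\setminus\overline I$ and $\gamma(x)=1/(s-x)$. For
$f\in C_c^\infty(I)$ we have
$$(\gamma_*f)'\circ\gamma=f'+\frac{\gamma''}{\gamma'}f=f'+\frac{2f}{s-x}.$$
So (\ref{vector}) gives
$$\bigl(\Ad V(\gamma)^*\,T(\gamma_*f)-T(f)\bigr)\Omega
=\varphi_1\Bigl(\frac{2f}{s-x}\Bigr)\otimes\tau_1.$$
For $h\in C_c^\infty(I)$ take $f=(s-x)h/2$ and define
\begin{equation}\label{explicit}
\Phi(h)=\Ad V(\gamma)^*\,T(\gamma_*f)-T(f).
\end{equation}
For any $f\in C_c^\infty(I)$ define $\Theta(f)=T(f)-\Phi(f')$. These are
elements of $\X(I)$ satisfying (a).

Since $\Ad V(\gamma)\X(I)=\X(\gamma I)$, it follows that for every $I\in\I$ and
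all $h,f$ supported in $I$ there are unique $\Phi(h),\Theta(f)\in\X(I)$ which
act on $\Omega$ as in (a). By uniqueness they are linear, compatible with
inclusions of intervals, and covariant. A partition of unity extends them to
$\E_1$ and $\E_2$, and passing to a common refinement shows that the result does
not depend on the partition. This proves (a) and (b). Property (c) follows from
(\ref{explicit}), Lemma \ref{Pbound}, (b) and a fixed finite partition of unity.

Extend $\Phi$ and $\Theta$ by complex linearity and put
$\Phi_n=\Phi(e^{in\theta})$, $\Theta_n=\Theta(e^{in\theta}\partial_\theta)$. By
(b) these operators lower the eigenvalues of $L$ by $n$, and by (c) they are
bounded by $C(1+|n|)^3(1+L)$. Hence $X=\Theta(f)+\Phi(h)$ preserves $\D$. The
operator $i[L,X]$ is again of this form, so the commutator theorem
\cite[Theorem X.37]{RS} gives essential self-adjointness. If $f$ and $h$ are
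supported in $I$, then (\ref{weak}) says that $y\eta\in\Dom X^*$ and
$X^*y\eta=yX\eta$. As $X^*=\overline X$, the closure of $X$ commutes with
$\B(I^c)$.
\end{proof}

From now on we use the same symbols for the closures.

\begin{lemma}\label{relations}
For a M\"obius vector field $\xi$, $\Theta(\xi)$ is the generator of
$V(\Exp\,t\xi)$. On $\D$ the operators $\Theta_n$ satisfy the Virasoro relations
with central charge $c^d$, and
$$[\Theta_m,\Phi_n]=-n\Phi_{m+n},\qquad[\Phi_m,\Phi_n]=\kappa^2m\,\delta_{m+n,0}.$$
\end{lemma}

\begin{proof}
Let $\H^{\rm fin}$ be the span of the eigenvectors of $L$. For
$\psi\in\H^{\rm fin}$ only finitely many modes contribute to the right side of
$$\langle\psi,T(k_R)\psi\rangle=\langle\psi,\Theta(k_R)\psi\rangle
+\langle\psi,\Phi(k_R')\psi\rangle.$$
As $R\to\infty$ we have $k_R\partial_x\to\partial_x$ and $k_R'\to0$ uniformly on
$\s1$. So Lemma \ref{Pbound} gives $\Theta(1)=P$. The M\"obius transforms of
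$\partial_x$ span the M\"obius vector fields, and the first assertion follows by
covariance. Differentiating Lemma \ref{fields}(b) now gives the relations
involving $\Theta_m$ for $m=0,\pm1$.

Consider the fields $\Phi(z)=\sum_n\Phi_nz^{-n-1}$ and
$\Theta(z)=\sum_n\Theta_nz^{-n-2}$ on $\H^{\rm fin}$. By Lemma
\ref{fields}(c),(d), the matrix elements of the commutator of any two of them
are distributions of uniformly bounded order supported on the diagonal of
$\s1\times\s1$. They are therefore annihilated by a fixed power of $z-w$, cf.\
\cite[Appendix A]{CKLW}. By the existence theorem \cite[Theorem 4.5]{Kac} the
two fields generate a vertex algebra from $\Omega$, with translation operator
$\Theta_{-1}$. It is graded by $L\geq0$ and its weight zero subspace is
$\CC\Omega$.

Put $j=\Phi_{-1}\Omega$ and $\nu=\Theta_{-2}\Omega$. By Lemma \ref{fields}(a)
and (\ref{norms}),
$$\Phi_1j=\kappa^2\Omega,\qquad\Theta_2\nu=\tfrac12c^d\,\Omega,\qquad
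\Theta_1j=\Theta_1\nu=0.$$
Also $\Theta_0j=j$ and $\Theta_0\nu=2\nu$. Skew-symmetry gives
$\Phi_0j=-\Phi_0j+\Theta_{-1}\Phi_1j=-\Phi_0j$, so $\Phi_0j=0$. The commutator
formula now yields all the stated relations in the vertex algebra. In particular
their smeared versions hold on $\Omega$.

To extend them to $\D$, let $X$ be a polynomial in fields smeared in an interval
$I$, with formal adjoint $X^\dagger$. By Lemma \ref{fields}(d),
$\langle X^\dagger\psi,y\Omega\rangle=\langle\psi,yX\Omega\rangle$ for
$\psi\in\D$ and $y\in\B(I^c)$. Thus $X\Omega=0$ implies $X=0$ on $\D$. So the
smeared relations hold on $\D$ for test functions supported in a common
interval, and by a partition of unity for all test functions.
\end{proof}

We can now compare the two M\"obius symmetries.

\begin{lemma}\label{local}
Let $\xi$ be a M\"obius vector field and $t\in\RR$. Let $I,\tilde I$ be bounded
intervals with $\Exp(s\xi)\overline I\subset\tilde I$ for all $s$ between $0$
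and $t$. If $h\in C^\infty(\s1)$ equals $\xi'$ on $\tilde I$ and
$Y=\Theta(\xi)+\Phi(h)$, then
$$\Ad U(\Exp\,t\xi)\,y=\Ad e^{itY}y,\qquad y\in\A(I).$$
\end{lemma}

\begin{proof}
Choose $f\in C_c^\infty(\RR)$ equal to $\xi$ on $\tilde I$. The left side is
then $\Ad e^{itT(f)}y$. Choose an interval $I_1$, with closure in $\tilde I$,
containing all the $\Exp(s\xi)I$. On $\Dom L$ we have $Y=T(f)+Z$, where
$Z=\Theta(\xi-f)+\Phi(h-f')$ is affiliated with $\B(I_1^c)$. By Trotter's
formula $e^{itY}$ is the strong limit of $(e^{itT(f)/n}e^{itZ/n})^n$. For $s$
between $0$ and $t$ the operator $\Ad e^{isT(f)}y$ lies in
$\A(I_1)\subset\B(I_1)$. Hence the factors $e^{itZ/n}$ drop out of the adjoint
action on $y$.
\end{proof}

\begin{theorem}\label{structure}
Let $\A$ be a conformal net with central charge $c$. Then $\A^d$ is a conformal
net, with energy-momentum tensor $\Theta$ and central charge
$c^d=c-12\kappa^2$. The net $\A$ is strongly additive if and only if $\kappa=0$.
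If $\kappa>0$, there is a strongly additive conformal net $\C$, possibly
trivial, with central charge $c^d-1$, and a unitary identification
$\H=\F\otimes\H_\C$ such that
\begin{eqnarray}
\A^d(I)&=&\A_\uone(I)\otimes\C(I),\qquad I\in\I,\\
T(f)&=&\Theta(f)+\kappa J(f'),\qquad f\in C_c^\infty(\RR).\label{improved}
\end{eqnarray}
Here $J$ is the current of the first factor.
\end{theorem}

\begin{proof}
By Lemma \ref{relations} the $\Theta_n$ form a unitary positive energy
representation of the Virasoro algebra, and $e^{2\pi i\Theta_0}=1$. It
integrates to a strongly continuous projective representation of $\Diff$
\cite{GW,TL} which extends $V$. We keep the symbol $V$ for it.

Covariance follows as in \cite[Proposition 3.7]{C2}. The group of
diffeomorphisms with compact support in $I$ is simple, hence generated by
exponentials. By Lemma \ref{fields}(d) and (ii), $V(\gamma)\in\B(I)$ whenever
$\gamma$ is the identity on $I^c$. Suppose next that $\gamma I=I$. For every
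$I_1\supset\overline I$, $\gamma$ agrees on $I$ with a diffeomorphism supported
in $I_1$, so $\Ad V(\gamma)\B(I)\subset\B(I_1)$. By (ii), applied to $\gamma$
and $\gamma^{-1}$, we get $\Ad V(\gamma)\B(I)=\B(I)$. The general case follows
by composing with a M\"obius transformation. Thus $\B$ is a conformal net, and
the value of $c^d$ is given by (\ref{charges}).

If $\A$ is strongly additive then $V=U$, so $T(f)\Omega\in\K_2\otimes\M_2$ and
$\kappa=0$. Conversely let $\kappa=0$. Then $\Phi=0$, and Lemma \ref{local}
gives $U(\Exp\,t\xi)y\Omega=V(\Exp\,t\xi)y\Omega$ for $y\in\A(I)$ and small $t$.
Hence $U=V$ on $\psl$. The nets $\A$ and $\B$ agree on a half-line, so they
coincide.

Now let $\kappa>0$. Apply Lemma \ref{local} with $\xi(x)=x$ and $h=1$. The
operator $Y=\Theta(\xi)+\Phi_0$ annihilates $\Omega$, and $U$ and $V$ agree on
dilations. Therefore $e^{itY}y\Omega=e^{it\Theta(\xi)}y\Omega$ for $y\in\A(I)$
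and small $t$. It follows that $Y=\Theta(\xi)$, that is, $\Phi_0=0$.

So the operators $J_n=\Phi_n/\kappa$ form a unitary positive energy
representation of the Heisenberg algebra with $J_0=0$. Consequently
$\H=\F\otimes\H_\C$, where $\H_\C$ is the closed span of the finite energy
vectors annihilated by all $J_n$ with $n>0$. This gives (\ref{improved}). By
Lemma \ref{relations}, $\Theta-\Theta_\F\otimes1$ commutes with $J$. Hence it
equals $1\otimes\Theta_\C$ for a Virasoro field $\Theta_\C$ with central charge
$c^d-1$, and $V$ factorizes accordingly. Lemma \ref{fields}(d), locality and
Haag duality give
$$\A_\uone(I)\otimes1\subset\B(I)\subset(\A_\uone(I^c)\otimes1)'
=\A_\uone(I)\otimes B(\H_\C).$$
By the splitting theorem of Ge and Kadison \cite{GK}, a von Neumann algebra
between $M\otimes1$ and $M\otimes N$, with $M$ a factor, has the form
$M\otimes N_0$. Thus $\B(I)=\A_\uone(I)\otimes\C(I)$. The axioms of a conformal
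net and strong additivity pass from $\B$ to $\C$.
\end{proof}

\begin{remark}{\rm
No assumption on the eigenspaces of $L$ was needed. Once $\A^d$ is known to be a
conformal net, the general theory applies to it. In particular it is split
\cite{MTW} and is generated by a unitary vertex operator algebra
\cite{HT1,HT2}.}
\end{remark}

\section{Virasoro nets and the $\uone$ current}

Let $c>1$ and $\kappa_0=\sqrt{(c-1)/12}$. On $\F$ consider the operators
\begin{equation}
T_0(f)=\Theta_\F(f)+\kappa_0J(f'),\qquad f\in C_c^\infty(\RR).
\end{equation}
They are covariant under translations and dilations. They obey the commutation
relations of an energy-momentum tensor with central charge $c$, and their vacuum
expectation values are those of the tensor $T$ of $\Vir_c$ \cite{BS}, see also
\cite[Section 4]{C2}. This places $\Vir_c$, restricted to $\RR$, inside
$\A_\uone$. It does not tell us whether the vacuum is cyclic for $T_0$ in $\F$,
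and this is part of what we now prove.

\begin{theorem}\label{virasoro}
For every $c>1$ the dual net of $\Vir_c$ is isomorphic to $\A_\uone$, by a
unitary which carries $T(f)$ to $T_0(f)$ for all $f\in C_c^\infty(\RR)$.
\end{theorem}

\begin{proof}
Let $\A=\Vir_c$. There is an isometry $w:\H\to\F$ with
$$w\,T(f_1)\cdots T(f_n)\Omega=T_0(f_1)\cdots T_0(f_n)\Omega,\qquad
f_1,\dots,f_n\in C_c^\infty(\RR),$$
and it intertwines translations and dilations. The span of the vectors
$T(f_1)\cdots T(f_n)\Omega$ is dense, translation invariant and contained in
$\Dom P$. It is thus a core for $P$ and, by Lemma \ref{Pbound}, for each $T(f)$.
It follows that $we^{iT(f)}=e^{iT_0(f)}w$.

Let $I=(a,b)$ be bounded and $y\in\A_\uone(I)$. If $f$ has compact support in
$(-\infty,a)$ or in $(b,\infty)$, then $y$ commutes with $e^{iT_0(f)}$, so
$w^*yw$ commutes with $e^{iT(f)}$. Hence $w^*yw\in\A^d(I)$. In particular
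$w^*J(h)\Omega\in\S(I)$ for $h\in C_c^\infty(I)$. By Lemma \ref{weights} with
$m=1$, and by (\ref{norms}),
$$w^*J(h)\Omega=\varphi_1(h)\otimes\sigma,\qquad\sigma\in\M_1,\quad
\|\sigma\|\leq\frac1{2\pi}.$$
The vectors $J(f')\Omega$ and $\Theta_\F(f)\Omega$ are orthogonal. Using
(\ref{vector}) we obtain
$$\|\varphi_1(f')\|^2\langle\sigma,\tau_1\rangle
=\langle w^*J(f')\Omega,T(f)\Omega\rangle
=\langle J(f')\Omega,T_0(f)\Omega\rangle
=\frac{\kappa_0}{4\pi^2}\|\varphi_1(f')\|^2.$$
The Cauchy--Schwarz inequality gives $\kappa\geq\kappa_0>0$. By Theorem
\ref{structure}, $\A^d=\A_\uone\otimes\C$, where $\C$ has central charge
$$c^d-1=12(\kappa_0^2-\kappa^2)\leq0.$$
Hence $\C$ is trivial and $\kappa=\kappa_0$, and (\ref{improved}) becomes
$T=T_0$.
\end{proof}

\begin{corollary}\label{smallc}
The only conformal nets with central charge $c\leq3/2$ which are not strongly
additive are the nets $\Vir_c$ with $1<c\leq3/2$.
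\end{corollary}

\begin{proof}
If $\A$ is not strongly additive then $1\leq c^d<c\leq3/2$. A nontrivial
conformal net has central charge at least $1/2$ \cite{FQS}, so $\C$ is trivial.
Thus $\H=\F$ and $T=T_0$. By Theorem \ref{virasoro} the vacuum is cyclic for the
subnet generated by $T$, which therefore coincides with $\A$.
\end{proof}

\begin{corollary}
A strongly additive conformal net is the dual of a conformal net which is not
strongly additive if and only if it has $\A_\uone$ as a tensor factor.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem \ref{structure}. Conversely, if
$\A_\uone\otimes\C$ is strongly additive then so is $\C$. The dual net of a
tensor product is the tensor product of the dual nets. Hence
$\A_\uone\otimes\C$ is the dual of $\Vir_c\otimes\C$ for every $c>1$.
\end{proof}

\begin{remark}{\rm
The nets $\Vir_c\otimes\Vir_{1/2}$, $c>1$, show that the bound $3/2$ is sharp.
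Theorem \ref{virasoro} also shows that the algebras of half-lines and the vacuum
vector are the same, up to a unitary, for all $\Vir_c$ with $c>1$. These data
therefore do not determine the central charge.}
\end{remark}

\section{Strong additivity and infinite dimension}

In this section $\A$ is a conformal net which is not strongly additive,
$\B=\A^d=\A_\uone\otimes\C$ and $\kappa>0$. We write $W(h)$ for $W(h)\otimes1$.
Then (\ref{weylJ})--(\ref{covJ}) hold with $\Theta$ in place of $\Theta_\F$. We
begin with a variant of the criterion in \cite[Proposition 4.1]{C1} which does
not require irreducibility.

\begin{proposition}\label{criterion}
Let $\pi$ be a representation of $\A$ on $\H$ with $\pi_I(\A(I))\subset\B(I)$
for all $I\in\I$. If $\pi$ has a nonzero subrepresentation with finite
dimension, then there is a normal conditional expectation of $\B(I)$ onto
$\pi_I(\A(I))$.
\end{proposition}

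\begin{proof}
We have the inclusions
$$\pi_I(\A(I))\subset\B(I)\subset\pi_{I^c}(\A(I^c))'.$$
Let $\sigma$ be the subrepresentation and $e$ the projection onto its space. Let
$E_0$ be a normal conditional expectation of $\sigma_{I^c}(\A(I^c))'$ onto
$\sigma_I(\A(I))$. For $y\in\B(I)$ the compression $eye$ commutes with
$\sigma_{I^c}(\A(I^c))$. As $\A(I)$ is a factor, $\sigma_I$ is faithful, and
$y\mapsto\pi_I\sigma_I^{-1}(E_0(eye))$ is the required expectation.
\end{proof}

\begin{lemma}\label{noexp}
If $I$ is bounded, there is no normal conditional expectation of $\B(I)$ onto
$\A(I)$.
\end{lemma}

\begin{proof}
Let $I=(a,b)$, $\xi(x)=(x-a)(b-x)$ and $g_t=\Exp\,t\xi$. Assume that $E$ is such
an expectation, and let $\omega$ be the vacuum state. Fix $h\in C_c^\infty(I)$
and put $z=E(W(h))$.

Given $t\in\RR$, choose an interval $I_0$ with closure in $I$ which contains the
supports of all $h\circ g_{-s}$ with $|s|\leq|t|$. Choose $f\in C_c^\infty(I)$
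equal to $\xi$ near $\overline{I_0}$. We apply Trotter's formula to
$T(f)=\Theta(f)+\kappa J(f')$. By (\ref{weylJ}), (\ref{covJ}) and $\xi''=-2$,
\begin{equation}\label{phase}
\Ad e^{isT(f)}\,W(h)=e^{i\vartheta_s}W(h\circ g_{-s}),\qquad
\vartheta_s=-\frac\kappa\pi\int_0^s\!\int h(g_{-u}x)\,dx\,du,
\end{equation}
for $|s|\leq|t|$.

Let $I_1,I_2$ be the components of $I\setminus\overline{I_0}$ and put
$\N=\A(I^c)\vee\A(I_1)\vee\A(I_2)$. Since $e^{isT(f)}\in\A(I)$, we have
$$\Ad e^{isT(f)}z=e^{i\vartheta_s}E(W(h\circ g_{-s})),\qquad|s|\leq|t|.$$
This operator lies in $\A(I)$. It commutes with $\A(I_1)$ and $\A(I_2)$, because
$W(h\circ g_{-s})\in\B(I_0)$ does. So it commutes with $\N$.

We claim that $T(k)$, where $k=\xi-f$, is affiliated with $\N$. Put
$\chi_\varepsilon(x)=\chi((x-a)/\varepsilon)+\chi((x-b)/\varepsilon)$. Since
$k(a)=k(b)=0$, the Sobolev norms of $k\chi_\varepsilon$ in $H^1$ and $H^2$ are
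$O(\varepsilon^{1/2})$ and $O(\varepsilon^{-1/2})$. Hence $k\chi_\varepsilon$ is
bounded in $H^{3/2}$ and tends weakly to $0$ there. Taking convex combinations,
we find smooth vector fields $k^{(n)}\to k$ in $H^{3/2}$ which vanish near $a$,
$b$ and $\overline{I_0}$. Each $T(k^{(n)})$ is affiliated with $\N$. For an
eigenvector $\psi$ of $L_0$ the vectors $L_m\psi$ are mutually orthogonal, and
$\|L_m\psi\|^2\leq C_\psi(1+|m|)^3$. So $T(k^{(n)})\to T(k)$ on the finite
energy vectors, which form a common core. The convergence then holds in the
strong resolvent sense, and the claim follows.

Trotter's formula for $T(\xi)=T(f)+T(k)$ now gives
$\Ad U(g_t)z=\Ad e^{itT(f)}z$. As $\omega$ is invariant under $U(g_t)$, we
conclude that
\begin{equation}\label{constant}
\omega(z)=e^{i\vartheta_t}\,(\omega\circ E)\bigl(\Ad V(g_t)W(h)\bigr),
\qquad t\in\RR.
\end{equation}

Let $t\to\pm\infty$. The unitaries $V(g_t)$ converge weakly to the projection
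onto $\CC\Omega$, and $\Omega$ is separating for $\B(I)$. Hence
$\Ad V(g_t)W(h)$ converges $\sigma$-weakly to the scalar $\omega(W(h))$, which
is not zero. Moreover $g_u'(x)=\xi(g_ux)/\xi(x)$ and
$\int_\RR\xi(g_ux)\,du=b-a$ for $x\in I$. So $\vartheta_t$ has finite limits
$\vartheta_\pm$, with
$$\vartheta_+-\vartheta_-=-\frac{\kappa(b-a)}\pi\int\frac{h}{\xi}\,dx.$$
Since $\omega\circ E$ is normal, (\ref{constant}) forces
$e^{i\vartheta_+}=e^{i\vartheta_-}$. As $\kappa>0$, this is false for a suitable
$h$.
\end{proof}

The next construction extends to arbitrary nets the one given for the Virasoro
algebra in \cite{BS}.

\begin{lemma}\label{reps}
For every $q\in\RR$ there is a representation $\pi^q$ of $\A$ on $\H$ with
$\pi^q_I(\A(I))\subset\B(I)$ for all $I\in\I$, whose conformal Hamiltonian is
$L+(q^2+\kappa^2)/2$. For bounded $I$, $\pi^q_I$ is the restriction to $\A(I)$
of an automorphism of $\B(I)$.
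\end{lemma}

\begin{proof}
Put $\rho=(q-\kappa r')/r$. For bounded $I$ choose $u\in C_c^\infty(\RR)$ with
$u'=\rho$ near $\overline I$, and let $\pi^q_I$ be the restriction of $\Ad W(u)$
to $\A(I)$. By (\ref{weylJ}), $\Ad W(u)$ restricts to an automorphism of $\B(I)$
which does not depend on the choice of $u$. In particular the $\pi^q_I$ are
compatible with inclusions of bounded intervals.

Suppose that $R_sI$ is bounded for all $s$ between $0$ and $t$. We claim that
\begin{equation}\label{rotation}
\pi^q_{R_tI}\circ\Ad U(R_t)=\Ad V(R_t)\circ\pi^q_I.
\end{equation}
Choose a bounded $\tilde I$ containing the closures of these intervals, and
$u\in C_c^\infty(\RR)$ with $u'=\rho$ on $\tilde I$. The function
$h=(q-ru')/\kappa$ is smooth on $\s1$ and equals $r'$ on $\tilde I$. By Lemma
\ref{local}, $\Ad U(R_t)$ agrees on $\A(I)$ with $\Ad e^{itY}$, where
$Y=\Theta(r)+\kappa J(h)$. By (\ref{weylJ}) and (\ref{weylT}), up to an additive
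constant,
$$\Ad W(u)\,Y=\Theta(r)+J(ru'+\kappa h)=L+qJ_0=L.$$
This proves (\ref{rotation}).

For an arbitrary $I\in\I$, the rotations $R_t$ for which $R_tI$ is bounded form
a nonempty connected set. By (\ref{rotation}) the formula
$$\pi^q_I=\Ad V(R_t)^*\circ\pi^q_{R_tI}\circ\Ad U(R_t)$$
does not depend on the choice of such a rotation. It defines a representation of
$\A$ with $\pi^q_I(\A(I))\subset\B(I)$, and (\ref{rotation}) then holds for all
$I$ and $t$.

A direct computation gives
$$\kappa f'+\rho f=\kappa\,\partial_\theta\tilde f+q\tilde f,\qquad
\rho^2-2\kappa\rho'=\frac{q^2+\kappa^2}{r^2}.$$
Together with (\ref{weylJ}), (\ref{weylT}) and (\ref{improved}), this shows that
for $f$ supported in a bounded interval
\begin{equation}
\pi^q(T(f))=\Theta(f)+J(\kappa\,\partial_\theta\tilde f+q\tilde f)
+\frac{q^2+\kappa^2}{4\pi}\int_0^{2\pi}\tilde f\,d\theta.
\end{equation}
Both sides are covariant under rotations, so the formula holds for $f$ supported
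in any interval. Adding it over a decomposition $r=f^{(1)}+f^{(2)}$ gives the
conformal Hamiltonian.
\end{proof}

\begin{theorem}\label{infinite}
Let $\A$ be a conformal net which is not strongly additive, and let $c$ and
$c^d$ be the central charges of $\A$ and $\A^d$. For every real number
$h\geq(c-c^d)/24$ the net $\A$ has a sector with lowest weight $h$ and infinite
statistical dimension.
\end{theorem}

\begin{proof}
By (\ref{charges}) we can write $h=(q^2+\kappa^2)/2$ with $q\in\RR$. Let $\N_q$
be the von Neumann algebra generated by $\pi^q$. By Lemma \ref{reps} and
Trotter's formula, $e^{itL}\in\N_q$ for all $t$. Hence every projection in
$\N_q'$ preserves $\ker L=\CC\Omega$, and so it acts as $0$ or $1$ on the
closure of $\N_q\Omega$. The subrepresentation of $\pi^q$ on this closure is
therefore irreducible, and its lowest weight is $h$.

If its dimension were finite, Proposition \ref{criterion} would give, for a
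bounded $I$, a normal conditional expectation of $\B(I)$ onto $\pi^q_I(\A(I))$.
By the last assertion of Lemma \ref{reps} there would then be one onto $\A(I)$.
This contradicts Lemma \ref{noexp}.
\end{proof}

\begin{corollary}
A conformal net with at most countably many sectors of infinite statistical
dimension is strongly additive.
\end{corollary}

\begin{remark}{\rm
The corollary puts no restriction on the number of sectors with finite
dimension, so it covers nets which are far from rational, in contrast with the
criterion of \cite{LX}. Its converse is false: $\Vir_1$ is strongly additive
\cite{Xu} and has a continuum of sectors with infinite dimension \cite{C1}.}
\end{remark}

\end{document}
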